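\documentclass[10pt,reqno,a4paper]{amsart}
\usepackage{amssymb,mathtools,hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\N}{\mathbb N}
\newcommand{\cR}{\mathcal R}
\newcommand{\cH}{\mathcal H}
\newcommand{\cB}{\mathcal B}
\newcommand{\bH}{\mathbf H}
\newcommand{\bu}{\mathbf u}
\newcommand{\be}{\mathbf e}
\newcommand{\Dom}{\operatorname{Dom}}
\newcommand{\loc}{\mathrm{loc}}
\renewcommand{\Im}{\operatorname{Im}}

\title[Multi-bubble blow-up for CM-DNLS]{Classification of multi-bubble blow-up solutions for the Calogero--Moser derivative nonlinear Schr\"odinger equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

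\begin{document}

\begin{abstract}
We classify finite-time blow-up for the Calogero--Moser derivative nonlinear Schr\"odinger equation on the line, with any number of bubbles, in $H^s$ for every $s\ge0$, and without chirality. The bubbles concentrate at pairwise distinct points. Each of them either has a quantized scale $\lambda(t)\sim(T-t)^{2k}$ with $2k<s+\frac12$, or satisfies $\lambda(t)=o((T-t)^{s+\frac12})$, up to a logarithm when $s+\frac12$ is an even integer. Jeong, Kim, Kim and Kwon had treated one bubble and odd integers $s\ge3$.

For $s\ge1$ the exponent $s+\frac12$ is optimal. We construct smooth chiral solutions with any prescribed collection of quantized rates, solutions with every power rate $(T-t)^p$, $p>\frac32$, and smooth solutions with a super-polynomial rate. The last behavior cannot arise from smooth compactly supported data.

The proof identifies the bubbles with the eigenvectors of $x+2TL$, where $L$ is the Lax operator of the initial datum, and computes the rates by perturbing these embedded eigenvalues.
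\end{abstract}
\maketitle

\section{Introduction}

We study finite-time blow-up for the \emph{Calogero--Moser derivative nonlinear Schr\"odinger equation}
\begin{equation}\label{CM}
i\partial_tu+\partial_{xx}u+2D_+(|u|^2)u=0,\qquad u(0)=u_0,\qquad x\in\R. \tag{CM-DNLS}
\end{equation}
Here $D=-i\partial_x$, $D_+=D\Pi_+$, and $\Pi_+$ is the orthogonal projection onto the space $L^2_+$ of functions with nonnegative frequencies.

\subsection{Calogero--Moser derivative nonlinear Schr\"odinger equation}
The equation is a mass-critical continuum limit of the Calogero--Moser particle system \cite{ABW}. G\'erard and Lenzmann \cite{GL} found a Lax pair for \emph{chiral} solutions, those with $u(t)\in L^2_+$. It persists for smooth non-chiral solutions \cite{CP,KKK} in the form
\begin{equation}\label{lax}
\partial_tL_u=[\mathcal P_u,L_u],\qquad L_u=D-u\Pi_+\bar u,\qquad \mathcal P_u=i\partial_{xx}+2iuD_+\bar u,
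\end{equation}
and \eqref{CM} itself reads $\partial_tu=\mathcal P_uu$. By \cite[Section 4]{GL}, the nonzero $H^1$ solutions of $L_vv=0$ are exactly the solitons
\[
[\cR]_{\lambda,\gamma,y}(x)=\frac{e^{i\gamma}}{\sqrt\lambda}\cR\Big(\frac{x-y}\lambda\Big),\qquad \cR(x)=\frac{\sqrt2}{x+i},\qquad \|\cR\|_{L^2}^2=2\pi .
\]

\subsection{Blow-up dynamics and soliton resolution}
The Cauchy problem is locally well posed in $H^s$, with a lifespan depending on the norm of the data, for $s>\frac12$ \cite{MP} and for $s>\frac14$ \cite{CFL}. See \cite{CFL2,Ha} for lower regularity. Killip, Laurens and Vi\c san \cite{KLV} proved an explicit formula for chiral solutions and global well-posedness in $L^2_+$ below the mass $2\pi$. Above this mass, smooth single-bubble solutions with $\lambda(t)\sim(T-t)^{2k}$ were built in \cite{KKK} ($k=1$, chiral) and \cite{JK} (all $k$, non-chiral). Kim and Kwon \cite{KK} showed that every $H^1$ blow-up solution splits into $N$ contracting solitons and a remainder that converges in $L^2$.

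The closest result to ours is that of Jeong, Kim, Kim and Kwon \cite[Theorem 1.3]{JKKK}. They assume $N=1$ and $u_0\in H^{2L+1}$ with $L\in\N$. They prove that either $\lambda(t)\sim(T-t)^{2k}$ with $1\le k\le L$, or $\lambda(t)\lesssim(T-t)^{2L+\frac32}$. They leave open the multi-bubble case, the other Sobolev exponents, the existence of the second (``exotic'') regime, and chiral examples with $k\ge2$.

Two later works are related. On the torus, Chen and Lenzmann \cite{CL} classified blow-up for chiral finite-gap data, where the explicit formula becomes finite-dimensional. They found distinct concentration points and quantized rates, constructed multi-bubble examples with $k=1$, and announced rational blow-up data on the line. Tian and Zhang \cite{TZ} obtained a bubble decomposition in $L^2_+$ under additional structural hypotheses. Their main theorem does not address rates.

\subsection{Main results}
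\begin{defn}
Let $s\ge0$. An \emph{$H^s$-solution} on $[0,T)$ is a function $u\in C([0,T);H^s)$ which, locally in time, is a uniform limit in $H^s$ of $H^\infty$ solutions. It \emph{blows up} at $T<\infty$ if $\{u(t)\}_{t<T}$ is not precompact in $L^2$.
\end{defn}

This class contains the solutions given by the local theory. For $s>0$, blow-up is equivalent to unboundedness of $\|u(t)\|_{H^s}$ (Proposition \ref{bubbles}). We call $f(t)$ \emph{precompact as $t\to T$} if $f(t_n)$ has an $L^2$-convergent subsequence whenever $t_n\to T$.

\begin{thm}[Classification]\label{main}
Let $s\ge0$ and let $u$ be an $H^s$-solution that blows up at $T$. There are $N\ge1$, pairwise distinct points $y_1,\dots,y_N$, and parameters $\lambda_j(t)\to0$, $\gamma_j(t)$, $x_j(t)\to y_j$ such that
\begin{equation}\label{decomp}
\varepsilon(t)=u(t)-\sum_{j=1}^N[\cR]_{\lambda_j(t),\gamma_j(t),x_j(t)}
\end{equation}
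is precompact as $t\to T$. For each $j$, exactly one of the following holds.

(1) \textbf{Quantized regime.} There are an integer $1\le k<\frac s2+\frac14$ and $c\in\C\setminus\{0\}$ with
\[
\lambda_j(t)^{1/2}e^{i\gamma_j(t)}=(c+o(1))(T-t)^k .
\]

(2) \textbf{Exotic regime.} We have
\[
\lambda_j(t)=\begin{cases}o\big((T-t)^{s+\frac12}\big),& s+\frac12\notin2\N,\\ o\big((T-t)^{s+\frac12}|\log(T-t)|\big),& s+\frac12\in2\N.\end{cases}
\]

If $s\ge1$, then $\varepsilon(t)\to u^*$ in $L^2$, where $u^*\in H^s\setminus\{0\}$ and $u^*(y_j)=0$ for all $j$. Moreover, for some $\nu_j\in\R$,
\begin{equation}\label{transl}
x_j(t)=y_j+2\nu_j(t-T)+o(T-t),
\end{equation}
and the error is $O((T-t)^2)$ if $s\ge2$. The data $T$, $u^*$, $(y_j,\nu_j)_{j\le N}$ determine $u$ among $H^1$-solutions.
\end{thm}

\begin{thm}[Existence of the scenarios]\label{exist}\leavevmode

(1) Let $y_1,\dots,y_N$ be distinct, $\nu_j\in\R$ and $k_j\in\N$. Let $w\in H^\infty$ satisfy
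\[
w(x)=q_j(x-y_j)^{2k_j-1}+O(|x-y_j|^{2k_j}),\qquad q_j\ne0,\quad 1\le j\le N.
\]
For some $T>0$ there is an $H^\infty$ solution that blows up at $T$ with these $y_j,\nu_j$, with $u^*=w$, and with
\[
\lambda_j(t)^{1/2}e^{i\gamma_j(t)}=\Big(-\frac{(2i)^{k_j}(2k_j-3)!!}{\sqrt2}\,q_j+o(1)\Big)(t-T)^{k_j}.
\]
Here $(-1)!!=1$. The solution is chiral if $w\in L^2_+$.

(2) For every $p>\frac32$ there is a single-bubble solution, of class $H^s$ for all $s<p-\frac12$, with $\lambda(t)=(c+o(1))(T-t)^p$ and $c>0$.

(3) For every $0<b<\frac12$ there is a single-bubble $H^\infty$ solution with $\log\lambda(t)=-(c+o(1))(T-t)^{-b}$ and $c>0$.
\end{thm}

\begin{thm}[Compactly supported data]\label{compact}
If $u_0\in C_c^\infty$ and $u$ blows up in finite time, then every bubble is in the quantized regime for some $k\in\N$.
\end{thm}

\subsection{Comments on the main results}
\begin{rem}[Comparison with \cite{JKKK}]
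The parameters in \eqref{decomp} are unique up to errors $o(\lambda_j)$ in $\lambda_j,x_j$ and $o(1)$ in $\gamma_j$. Indeed, two admissible sums of bubbles differ by a precompact family that tends weakly, hence strongly, to zero. So the case $N=1$, $s=2L+1$ of Theorem \ref{main} contains \cite[Theorem 1.3]{JKKK}, with $o$ in place of $O$ in the exotic regime. For $s+\frac12\notin2\N$, the theorem proves the statement conjectured in \cite[Remark 1.9]{JKKK}.
\end{rem}

\begin{rem}[Optimality]
By Theorem \ref{exist}(2), the exponent $s+\frac12$ cannot be increased for any $s\ge1$. Theorem \ref{exist} also answers the existence questions of \cite[Remark 1.8]{JKKK}. In particular, Hermite interpolation provides $w=P(x)/(x+i)^M\in L^2_+$ with any prescribed jets, so all choices of $N,y_j,\nu_j,k_j$ occur for smooth chiral solutions. For other models, blow-up with a prescribed profile was constructed by different methods in \cite{JLR,KKO}.
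\end{rem}

\begin{rem}[What remains open]
For $s<1$ we prove neither the optimality of the exponent nor the convergence of $\varepsilon(t)$. We do not decide whether the logarithm is needed. Our exotic examples have one bubble and are not claimed to be chiral.
\end{rem}

\subsection{Strategy of the proof}\leavevmode

\emph{1. The position operator.} The Lax flow conjugates $x$ to $A_t=x+2tL_{u_0}$, so $|u(t)|^2dx$ is a spectral measure of $A_t$. This is a full-line, self-adjoint version of the mechanism behind the explicit formula of \cite{KLV}; see also \cite{KLMV}. As for Calogero--Moser particles \cite{KKS}, the commutator $[A_t,L_{u_0}]$ is a rank-one perturbation of $i$.

\emph{2. Bubbles are eigenvectors.} A virial identity shows that each eigenvalue of $A_T$ is simple and carries mass $2\pi$. Identities of this kind appear in \cite{GL}, and in \cite{CL}, where they also separate the concentration points.

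\emph{3. The limiting configuration.} For $s\ge1$ we identify $(A_T,L_{u_0})$ with an explicit pair on $L^2\oplus\C^N$, describing the field $u^*$ coupled to $N$ particles.

\emph{4. Identification of the rates.} For $t<T$ the eigenvalue dissolves, and $\lambda_j^{1/2}e^{i\gamma_j}$ measures the obstruction to continuing the eigenvector. This is a higher-order form of Fermi's golden rule; compare \cite{Mo,AHS}. The quantity $\lambda^{1/2}e^{i\gamma}$, and the idea of expanding it at $T$, come from \cite{JKKK}.

\emph{5. The inverse problem.} The Stone--von Neumann theorem turns a configuration back into a solution.

\smallskip\noindent\textbf{Organization of the paper.} Section \ref{s2} contains the operator theory. Sections \ref{s3}--\ref{s5} prove Theorem \ref{main}. Sections \ref{s6} and \ref{s7} prove Theorems \ref{exist} and \ref{compact}.

\section{Notation and preliminaries}\label{s2}

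We write $\langle f,g\rangle=\int f\bar g$ and $\|f\|=\|f\|_{L^2}$. Implicit constants may depend on the solution or configuration at hand, but not on time. Set $f^{[1]}(x,y)=\frac{f(x)-f(y)}{x-y}=\int_0^1f'(y+\theta(x-y))\,d\theta$. Minkowski's inequality gives
\begin{equation}\label{div}
\|f^{[1]}(\cdot,y)\|_{H^\sigma}\lesssim\|f\|_{H^{\sigma+1}},\qquad\sigma\ge0 .
\end{equation}

\subsection{The Lax operator}
For $v\in L^2$, define $L_vf=Df-v\Pi_+(\bar vf)$ on the set of $f\in L^2\cap L^\infty$ for which this distribution lies in $L^2$. Such $f$ are locally absolutely continuous and vanish at infinity, so $L_v$ is symmetric.

The kernel of $R_0=(D-i\kappa)^{-1}$ is bounded by $e^{-|\kappa||x-y|}$. Hence $\bar vR_0v$ has small Hilbert--Schmidt norm for large real $|\kappa|$, and
\[
R_0+R_0v\Pi_+(1-\bar vR_0v\Pi_+)^{-1}\bar vR_0
\]
inverts $L_v-i\kappa$. Thus $L_v$ is self-adjoint, and its resolvent depends continuously on $v\in L^2$. If $v\in L^4$, then $\Dom L_v=H^1$, with norms equivalent in terms of $\|v\|_{L^4}$.

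For $f\in\Dom L_v$ and bounded Lipschitz $\chi$ we have
\begin{gather}
\int_a^b|f'|\le(b-a)^{1/2}\|L_vf\|+\|v\|_{L^2(a,b)}\|\bar vf\|,\label{var}\\
\|[L_v,\chi]\|\le(1+\|v\|^2)\|\chi'\|_{L^\infty},\label{cut}
\end{gather}
because $[\chi,\Pi_+]$ has kernel $\frac i{2\pi}\chi^{[1]}$. Let $J$ be an interval of length $\ell$ with $\|v\|^2_{L^2(J)}\le\frac12$, and let $J'$ be its middle half. Apply \eqref{var} to $\chi f$, with $\chi$ supported in $J$, and absorb the last term. This gives
\begin{equation}\label{small}
\|f\|_{L^\infty(J')}+\|f'\|_{L^1(J')}\lesssim_{\|v\|}\ell^{-1/2}\|f\|+\ell^{1/2}\|L_vf\| .
\end{equation}
We call $\ell$ a \emph{small-mass scale} of $v$ if $\|v\|^2_{L^2(J)}\le\frac12$ whenever $|J|=\ell$. A precompact subset of $L^2$ has a common small-mass scale.

\subsection{Configurations}
A \emph{configuration} is either a function $w\in L^2$ (the case $N=0$), or a tuple $(w;y_1,\dots,y_N;\nu_1,\dots,\nu_N)$ with $w\in H^1$, distinct real $y_j$, $w(y_j)=0$, and real $\nu_j$. Put $\bH^\sigma=H^\sigma\oplus\C^N$ and $\bH=\bH^0$, and let $\be_j$ be the standard basis of $\C^N$. We call the first component of a vector its \emph{field component}. For $f\in\bH^\sigma$ with $\sigma>\frac12$, the value of this component at $y$ is written $f(y)$. Define
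\[
X=x\oplus\operatorname{diag}(y_j),\qquad \bu=w+\sqrt{2\pi}\sum_j\be_j,\qquad w_j=-\frac i{\sqrt{2\pi}}\,\frac w{x-y_j},
\]
and, for $f\in\Dom L_w$,
\begin{equation}\label{Ldef}
Lf=L_wf+\sum_j\langle f,w_j\rangle\be_j,\qquad L\be_j=w_j+\nu_j\be_j-i\sum_{l\ne j}\frac{\be_l}{y_l-y_j}.
\end{equation}
By \eqref{div}, $L$ is a bounded symmetric finite-rank perturbation of $L_w\oplus0$. We call $(X,L,\bu)$ the \emph{triple} of the configuration, and set
\[
\Sigma=\Dom X\cap\Dom L,\qquad\cH^\sigma=\Dom|L|^\sigma,\qquad C=1-\tfrac1{2\pi}\langle\cdot,\bu\rangle\bu .
\]

For $\tau\ne0$ we have $x+2\tau L_w=2\tau e^{-ix^2/4\tau}L_qe^{ix^2/4\tau}$ with $q=e^{ix^2/4\tau}w$. This defines a self-adjoint operator $X_\tau=X+2\tau L$, and we put $X_0=X$. The domains of any two of the operators $L$, $X_\tau$ ($\tau\in\R$) intersect in $\Sigma$. By \eqref{cut} and truncation, $\Sigma$ is a core for each of them. Hence $\tau\mapsto X_\tau$ is continuous in the strong resolvent sense, and its spectral measures depend continuously on $\tau$ when tested against bounded continuous functions.

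\begin{lem}[Commutation relations]\label{weyl}
The group $e^{i\alpha L}$ preserves $\Dom X_\tau$, the group $e^{i\alpha X_\tau}$ preserves $\Dom L$, and
\begin{align}
e^{i\alpha L}X_\tau e^{-i\alpha L}&=X_\tau+\int_0^\alpha e^{i\beta L}Ce^{-i\beta L}\,d\beta,\label{weyl1}\\
e^{-i\alpha X_\tau}Le^{i\alpha X_\tau}&=L+\int_0^\alpha e^{-i\beta X_\tau}Ce^{i\beta X_\tau}\,d\beta.\label{weyl2}
\end{align}
\end{lem}
\begin{proof}
By \eqref{Ldef} and the kernel of $[\chi,\Pi_+]$, the commutators $[\delta^{-1}\sin(\delta X),L]$ are uniformly bounded and tend strongly to $iC$ as $\delta\to0$. Duhamel's formula gives \eqref{weyl1} for $\tau=0$. Adding $2\tau L$ on the core $\Sigma$ gives it for all $\tau$. By \eqref{weyl1}, the commutators $[X_\tau,(e^{i\delta L}-1)/i\delta]$ also tend boundedly and strongly to $iC$. The same argument then gives \eqref{weyl2}.
\end{proof}

Differentiating \eqref{weyl1} at $\alpha=0$, we get
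\begin{equation}\label{form}
\langle Lf,X_\tau g\rangle-\langle X_\tau f,Lg\rangle=i\langle Cf,g\rangle,\qquad f,g\in\Sigma.
\end{equation}
Let $E$ be the spectral resolution of $L$ and put $\mu_f=\langle E(\cdot)f,\bu\rangle$. For $m\in C_c^\infty$, Fourier inversion in \eqref{weyl1} shows that $m(L)$ preserves $\Dom X_\tau$ and that
\begin{equation}\label{mcomm}
[m(L),X_\tau]f=-im'(L)f+\frac i{2\pi}\int m^{[1]}(L,\eta)\bu\,d\mu_f(\eta).
\end{equation}

\begin{lem}[Eigenvectors]\label{eig}
If $\phi$ is an eigenvector of $X_\tau$, then $|\langle\bu,\phi\rangle|^2=2\pi\|\phi\|^2$. Consequently the eigenvalues of $X_\tau$ are simple. They are exactly the atoms of the spectral measure of $\bu$, and each atom has mass $2\pi$. If $\bu\in\cH^s$, then $\phi\in\cH^s$.
\end{lem}
\begin{proof}
Since $\langle[m(L),X_\tau]\phi,\phi\rangle=0$, formula \eqref{mcomm} gives
\[
\langle m'(L)\phi,\phi\rangle=\frac1{2\pi}\iint m^{[1]}(\xi,\eta)\,d\overline{\mu_\phi}(\xi)\,d\mu_\phi(\eta).
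\]
By dominated convergence this extends to all $m\in C^1$ with bounded derivative. The choice $m(\xi)=\xi$ gives the first identity. An eigenspace of dimension two would contain a nonzero vector orthogonal to $\bu$, so the statements on eigenvalues follow.

Next take $m'=b^2$ with $b(\xi)=\min(1+|\xi|,n)^s$. Then $0\le m^{[1]}(\xi,\eta)\le b(\xi)^2+b(\eta)^2$, so
\[
\|b(L)\phi\|^2\le\pi^{-1}\|b(L)\phi\|\,\|b(L)\bu\|\,\|\phi\|\,\|\bu\| .
\]
Letting $n\to\infty$ finishes the proof.
\end{proof}

\begin{lem}[Sobolev norms]\label{sob}
Let $s\ge0$. Then $w\in H^s$ if and only if $\bu\in\cH^s$. In that case $\cH^\sigma=\bH^\sigma$ for $0\le\sigma\le s$. If $N=0$, then $\|w\|_{H^s}$ is bounded in terms of $\|w\|_{\cH^s}$ and a small-mass scale of $w$.
\end{lem}
\begin{proof}
First let $N=0$ and $0<\sigma<\frac12$. Let $B,B'$ be the operators $D,L_w$ in either order, and put $R_B=(B-i\kappa)^{-1}$ for dyadic $\kappa\ge1$. By \eqref{small}, $\|f\|_{L^\infty}\lesssim\kappa^{1/2}\|f\|+\kappa^{-1/2}\|Bf\|$. The resolvent identity reads $\langle(R_{B'}-R_B)f,g\rangle=\pm\langle\Pi_+(\bar wR_Bf),\bar wR_{B'}^*g\rangle$. Hence
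\[
\kappa^{\sigma+1}\|(R_{B'}-R_B)f\|\lesssim\kappa^{\sigma+\frac12}\|R_Bf\|_{L^\infty}\lesssim\sum_M\frac{\kappa^{\sigma+\frac12}M^{\frac12}}{\kappa+M}\|f_M\|,
\]
where $f_M$ is the dyadic spectral piece of $f$ on $1+|B|\sim M$. We also have
\[
\|(1+|B|)^\sigma f\|^2\sim\|f\|^2+\sum_\kappa\kappa^{2\sigma}\|f+i\kappa R_Bf\|^2 .
\]
Schur's test now shows that $\cH^\sigma=H^\sigma$. This settles $s<\frac12$. If $s\ge\frac12$, either hypothesis gives $w\in H^{1/4}\subset L^4$. So $\cH^1=\bH^1$, as is automatic for $N\ge1$. Interpolation settles $s\le1$.

Suppose $w\in H^r$ with $r\ge1$. By \eqref{div},
\begin{equation}\label{Bbd}
L-(D\oplus0)\ \text{ is bounded on }\bH^\sigma\text{ for }0\le\sigma\le r-1 .
\end{equation}
By induction, $\cH^\sigma=\bH^\sigma$ for $\sigma\le r$. If in addition $\bu\in\cH^s$ with $s>r$, then $\be_j\in\cH^s$ by Lemma \ref{eig}. So $L\be_j$ and $L\bu$ lie in $\bH^{r'}$, where $r'=\min(r,s-1)$. Their field components show first that $w_j\in H^{r'}$, and then that $Dw\in H^{r'}$. Finitely many iterations give $w\in H^s$. For $N=0$ all these steps are quantitative.
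\end{proof}

\begin{lem}[Rigidity]\label{rigid}
Let a unitary $S$ carry the triple of one configuration to the triple of another, where $w,w'\in H^1$. Then, after relabeling, the $y_j,\nu_j$ agree and $S\be_j=\be_j$. On $L^2$, the map $S$ is a constant $e^{i\theta}$, and $w'=e^{i\theta}w$.
\end{lem}
\begin{proof}
The $y_j$ are the eigenvalues of $X$, the $\sqrt{2\pi}\,\be_j$ are the eigenprojections of $\bu$, and $\nu_j=\langle L\be_j,\be_j\rangle$. On $L^2$, $S$ commutes with $x$. So it is multiplication by a unimodular function $m$, and $w'=mw$. Since $mL_w\bar m=L_{w'}$, the function $m$ commutes with $D$ and is constant.
\end{proof}

\section{Decomposition into bubbles}\label{s3}

In Sections \ref{s3}--\ref{s5}, $u$ is an $H^s$-solution on $[0,T)$ with $T<\infty$. We write $L=L_{u_0}$, $A_t=x+2tL$ and $\tau=t-T$. Section \ref{s2} applies to the configuration $u_0$, and $u_0\in\cH^s$.

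\begin{prop}[Conjugation]\label{conj}
For each $t\in[0,T)$ there is a unitary $U(t)$ on $L^2$ with
\[
U(t)u_0=u(t),\qquad U(t)LU(t)^*=L_{u(t)},\qquad U(t)A_tU(t)^*=x .
\]
\end{prop}
\begin{proof}
First let $u$ be smooth. The operators $i\mathcal P_{u(t)}$ are self-adjoint on $H^2$ and depend smoothly on $t$. By Kato's theorem \cite[Theorem X.70]{RS}, the equation $\partial_tU=\mathcal P_uU$ has a unitary propagator preserving $H^2$. The first two identities follow from $\partial_tu=\mathcal P_uu$ and \eqref{lax}.

Since $[x,D_+]=i\Pi_+$, we have $[x,\mathcal P_u]=2L_u$. More precisely, for $a_\delta=\delta^{-1}\sin\delta x$, the operators $[a_\delta,\mathcal P_u]:H^1\to L^2$ tend boundedly and strongly to $2L_u$. Integrating $\partial_t(U^*a_\delta U)=U^*[a_\delta,\mathcal P_u]U$ gives $U^*xU=x+2tL$ on the core $C_c^\infty$.

In general, such a unitary carries $A_{t+t'}$ to $x+2t'L_{u(t)}$ for every $t'$. So these unitaries can be composed, and we may assume that $u$ is a limit of smooth solutions $u_n$ on $[0,t]$. Let $U_n$ be their unitaries at time $t$. For $\chi\in C_c^\infty$ and $g\in L^2$, the vectors $f_n=\chi(L_{u_n(0)}+i)^{-1}g$ converge, and their limits are dense. By \eqref{cut}, $xU_nf_n$ and $L_{u_n(t)}U_nf_n$ are bounded in $L^2$. By \eqref{small}, the sequence $U_nf_n$ is therefore precompact. The same argument applies to $U_n^*$. Hence a subsequence of $U_n$ converges strongly to a unitary, and the identities pass to the limit through the resolvents.
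\end{proof}

We write $f^t=U(t)f$. Thus $u_0^t=u(t)$, and $|f^t|^2dx$ is the spectral measure of $f$ for $A_t$. As $t\to T$, it converges to the spectral measure of $f$ for $A_T$.

Let $y_1,\dots,y_N$ be the eigenvalues of $A_T$, where $N=0$ is allowed for now, and put $\Omega=\R\setminus\{y_1,\dots,y_N\}$. Let $\phi_j$ be the unit eigenvectors with $\langle u_0,\phi_j\rangle=\sqrt{2\pi}$. By Lemma \ref{eig}, $\phi_j\in\cH^s$. Moreover $|\phi_j^t|^2dx\to\delta_{y_j}$.

\begin{prop}[Bubbles]\label{bubbles}\leavevmode

(a) If $f\perp\phi_j$ for all $j$, then $f^t$ is precompact as $t\to T$.

(b) There are $\lambda_j(t)\to0$, $\gamma_j(t)$ and $x_j(t)\to y_j$ with $\|\sqrt{2\pi}\,\phi_j^t-[\cR]_{\lambda_j,\gamma_j,x_j}\|\to0$.

(c) The solution blows up at $T$ if and only if $N\ge1$. For $s>0$, this happens if and only if $\|u(t)\|_{H^s}$ is unbounded.
\end{prop}
\begin{proof}
(a) Each point of $\Omega$ has a neighborhood on which $u(t)$ has mass at most $\frac12$ for $t$ near $T$. By \eqref{small}, $g^t$ is bounded in $W^{1,1}_\loc(\Omega)$ for every $g\in\Dom L$. By density, every $f^t$ is precompact in $L^2_\loc(\Omega)$. If $f\perp\phi_j$ for all $j$, the limit of $|f^t|^2dx$ does not charge the $y_j$. So no mass escapes to these points or to infinity.

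(b) Let $t_n\to T$. Choose an interval $J_n$ on which $\phi_j^{t_n}$ has mass $\frac1{8\pi}$, this being the maximum over all intervals of length $|J_n|$. Then $J_n$ shrinks to $y_j$. Let $S_n$ be the unitary rescaling that sends $J_n$ to $[0,1]$. Fix $f\in\Dom L$ with $\langle f,\phi_j\rangle=\sqrt{2\pi}$, and put $v_n=S_nu(t_n)$ and $f_n=S_nf^{t_n}$.

By (a), both $v_n$ and $f_n$ equal $\sqrt{2\pi}\,S_n\phi_j^{t_n}+o(1)$ in $L^2_\loc$. So each fixed unit interval eventually carries mass at most $\frac12$ for $v_n$. Also $\|L_{v_n}f_n\|=|J_n|\,\|Lf\|\to0$. By \eqref{small}, a subsequence of $f_n$ converges in $L^2_\loc$, and locally boundedly, to some $v\in L^2\cap L^\infty$. This limit has mass $\frac14$ on $[0,1]$.

The products $\bar v_nf_n$ are bounded in $L^1$ and converge to $|v|^2$ in $L^2_\loc$. Thus $\Pi_+(\bar v_nf_n)\to\Pi_+|v|^2$ in $L^2_\loc$, and $L_vv=0$. Hence $v\in H^1$ is a soliton. As $\|v\|^2=2\pi$, we get $\sqrt{2\pi}\,S_n\phi_j^{t_n}\to v$ in $L^2$. The sequence $t_n$ was arbitrary, so the distance from $\sqrt{2\pi}\,\phi_j^t$ to the family of solitons tends to zero. The limits of $\lambda_j$ and $x_j$ follow from $|\phi_j^t|^2dx\to\delta_{y_j}$.

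(c) If $N=0$, then $\{u(t)\}$ is precompact by (a), and bounded in $H^s$ by Lemma \ref{sob} and Proposition \ref{conj}. If $N\ge1$, mass concentrates at a point. This excludes precompactness, and for $s>0$ it excludes boundedness in $H^s$.
\end{proof}

From now on $N\ge1$. Applying (a) to $u_0-\sqrt{2\pi}\sum_j\phi_j$ proves the decomposition \eqref{decomp} with distinct points $y_j$. We put $Z_j=\lambda_j^{1/2}e^{i\gamma_j}$.

\section{The limiting configuration}\label{s4}

\subsection{Estimates near a bubble}
Fix $j$. Choose $\vartheta_1,\vartheta_2\in C_c^\infty(-1,1)$ with $\int\vartheta_1=\int\vartheta_2\cR=1$ and $\int\vartheta_2=\int\vartheta_1\cR=0$. Define time-dependent functionals
\[
P_i(f)=\int\vartheta_i(Y)f^t(x_j+\lambda_jY)\,dY,\qquad i=1,2.
\]
Then $|P_i(f)|\lesssim\lambda_j^{-1/2}\|f\|$. If $\Phi\to\phi_j$ in $L^2$ as $t\to T$, then Proposition \ref{bubbles}(b) gives
\begin{equation}\label{Pphi}
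|P_2(\Phi)|\sim\lambda_j^{-1/2},\qquad P_1(\Phi)=o(\lambda_j^{-1/2}).
\end{equation}

\begin{lem}\label{local}
There is $\delta>0$ with the following properties.

(a) For $t$ close to $T$, $\lambda_j\le\ell\le\delta$ and $f\in\cH^1$,
\[
\sup_{|x-x_j|\le\ell}|f^t(x)|\lesssim|P_2(f)|+\ell^{-1/2}\|f\|+\ell^{1/2}\|Lf\| .
\]

(b) Let $t_n\to T$, and let $f_n$ be bounded in $\cH^1$ with $P_2(f_n)=0$ at time $t_n$. Then $P_1(f_n)$ is bounded, and
\[
\lim_{\rho\to0}\limsup_{n\to\infty}\sup_{|x-y_j|\le\rho}|f_n^{t_n}(x)-P_1(f_n)|=0 .
\]
\end{lem}
\begin{proof}
\underline{\textbf{Step 1.}} We show that a bounded solution of $Dg=\cR\Pi_+(\bar\cR g)$ lies in $\operatorname{span}\{1,\cR\}$. The right side has nonnegative frequencies, so $g$ extends to a bounded holomorphic function on the upper half-plane. Then $\Pi_+(\bar\cR g)=\sqrt2\,\frac{g-g(i)}{Y-i}$, and the equation becomes $g'=\frac{2i}{1+Y^2}(g-g(i))$. Thus $g-g(i)$ is a multiple of $\frac{Y-i}{Y+i}$.

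\underline{\textbf{Step 2.}} Let $t_n\to T$. Suppose that $g_n$ is bounded in $L^\infty$, that $\lambda_j^{1/2}\|L_{u(t_n)}g_n\|\to0$, and that $G_n(Y)=g_n(x_j+\lambda_jY)$ satisfies $\int\vartheta_2G_n\to0$. We claim that $G_n-\int\vartheta_1G_n\to0$ locally uniformly.

The potentials $v_n=e^{-i\gamma_j}\lambda_j^{1/2}u(t_n,x_j+\lambda_j\,\cdot)$ tend to $\cR$ in $L^2_\loc$, and $\|L_{v_n}G_n\|\to0$. By \eqref{var}, the $G_n$ are locally equicontinuous. If $G_n\to g$ along a subsequence, then $\bar v_nG_n\rightharpoonup\bar\cR g$ in $L^2$. So $g$ is as in Step 1. Since $\int\vartheta_2g=0$, it is constant, which proves the claim.

\underline{\textbf{Step 3.}} Choose $\delta$ so that $I=[y_j-3\delta,y_j+3\delta]$ contains no other $y_l$ and $\limsup_{t\to T}\|\varepsilon(t)\|_{L^2(I)}\|u_0\|<\frac14$. Suppose (a) fails. Cut off at scale $\ell_n$, use \eqref{cut}, and normalize. We obtain $g_n$ as in Step 2, supported in $|x-x_j|\le2\ell_n$, with $\|g_n\|_{L^\infty}=1$ and $\ell_n^{1/2}\|L_{u(t_n)}g_n\|\to0$.

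Fix $M$ with $\|\cR\|_{L^2(|Y|>M)}\|u_0\|<\frac14$. Apply \eqref{var} between $x$ and the nearer end of the support interval. For large $n$ this gives $|g_n(x)|\le\frac12$ when $|x-x_j|\ge M\lambda_j$. By Step 2, $|G_n|\le\frac12+o(1)$ also on $|Y|\le M$. This contradicts $\|g_n\|_{L^\infty}=1$.

For (b), let $g_n=\chi f_n^{t_n}$, where $\chi$ is a fixed cutoff equal to $1$ near $y_j$ and supported in $|x-y_j|\le\delta/2$. By (a) and \eqref{cut}, $\|g_n\|_{L^\infty}+\|L_{u(t_n)}g_n\|\lesssim1$. Step 2 controls the region $|x-x_j|\le M\lambda_j$ for each $M$. By \eqref{var}, the variation of $g_n$ on the rest of $|x-y_j|\le\rho$ is
\[
\lesssim\rho^{1/2}+\|\cR\|_{L^2(|Y|>M)}+\|\varepsilon(t_n)\|_{L^2(|x-y_j|\le\rho)}+o(1).
\]
Let $n\to\infty$, then $M\to\infty$ and $\rho\to0$.
\end{proof}

\subsection{The configuration at the blow-up time}
\begin{prop}\label{model}
Let $s\ge1$ and $\nu_j=\langle L\phi_j,\phi_j\rangle$. Then $\varepsilon(t)\to u^*$ in $L^2$, where $u^*\in H^s\setminus\{0\}$, and $(u^*;y_j;\nu_j)$ is a configuration. There is a unitary $W:L^2\to\bH$ that carries $(A_T,L,u_0)$ to the triple of this configuration, with $W\phi_j=\be_j$. For each $f$, the functions $f^t$ converge weakly to the field component of $Wf$.
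\end{prop}
\begin{proof}
\underline{\textbf{Step 1.}} By \eqref{small}, $f^t$ is bounded in $L^\infty_\loc(\Omega)$ for $f\in\cH^1$. This applies to $u(t)$. Hence $\Pi_+|u|^2$ is bounded in $L^2_\loc(\Omega)$, and the identity $Du=L_uu+u\Pi_+|u|^2$ bounds $u(t)$ in $H^1_\loc(\Omega)$. So $|u|^2$ is bounded in $L^1\cap H^1_\loc(\Omega)$, and \eqref{CM} bounds $\partial_tu$ in $H^{-1}_\loc(\Omega)$. Therefore $u(t)$ has a weak limit $u^*$. By precompactness, $\varepsilon(t)\to u^*$ in $L^2$.

\underline{\textbf{Step 2.}} Let $U(t_n)\to V$ weakly along some $t_n\to T$. Then $Vu_0=u^*$ and $V\phi_j=0$. By Proposition \ref{bubbles}(a),
\[
f^{t_n}-\sum_j\langle f,\phi_j\rangle\phi_j^{t_n}\to Vf\quad\text{in }L^2 .
\]
Hence $Wf=Vf+\sum_j\langle f,\phi_j\rangle\be_j$ is an isometry, and it intertwines $A_T$ with $X$.

Let $f\in\cH^1$. By \eqref{small}, $Vf$ lies in $W^{1,1}_\loc(\Omega)$ up to possible jumps, which \eqref{var} excludes after localization, since $u(t)$ is locally bounded on $\Omega$. So $Vf$ is continuous on $\Omega$. It is bounded near infinity by \eqref{small} and the tightness of $|u(t)|^2dx$. Near $y_j$, apply Lemma \ref{local}(b) to $f-\alpha_n\phi_j$ with $\alpha_n=P_2(f)/P_2(\phi_j)=O(1)$. This shows that $Vf$ has a two-sided limit at $y_j$. Thus $Vf$, and in particular $u^*$, is bounded and continuous on $\R$.

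Put $a_j=\langle f,\phi_j\rangle$. The products $\overline{u(t_n)}f^{t_n}$ are locally bounded on $\Omega$, and they equal
\[
\overline{u^*}\,Vf+\sqrt{2\pi}\sum_ja_j|\phi_j^{t_n}|^2+o_{L^1}(1).
\]
Since $\Pi_+\delta_y=\frac i{2\pi(x-y)}$ away from $y$, we can pass to the limit in $(Lf)^{t_n}=L_{u(t_n)}f^{t_n}$ on $\Omega$:
\begin{equation}\label{limeq}
VLf=DVf-u^*\Pi_+(\overline{u^*}\,Vf)+\sum_ja_jw_j,\qquad w_j=-\frac i{\sqrt{2\pi}}\frac{u^*}{x-y_j}.
\end{equation}
Taking $f=\phi_j$ gives $w_j\in L^2$, so $u^*(y_j)=0$. Then \eqref{limeq} and continuity give $Vf\in H^1(\R)$ for all $f\in\cH^1$. In particular $u^*\in H^1$, and we have a configuration. Call its Lax operator $\mathbf L$.

By \eqref{form}, $(y_l-y_j)\langle L\phi_j,\phi_l\rangle=-i$ for $l\ne j$. Together with \eqref{limeq}, this gives $WL\phi_j=\mathbf L\be_j$. Since $\langle Lf,\phi_j\rangle=\langle Wf,WL\phi_j\rangle$, we conclude that $WL\subset\mathbf LW$.

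\underline{\textbf{Step 3.}} The projection $WW^*$ commutes with the resolvents of $X$ and $\mathbf L$. So it equals $\mathbf 1_E\oplus1$ for a measurable set $E$, and it preserves $\bH^1$. Hence $E$ is null or has full measure. As $W$ is an isometry defined on an infinite-dimensional space, $E$ has full measure and $W$ is unitary.

If $u^*=0$, then $\C^N$ would be invariant under $X_\tau$. But $X_\tau$ is equivalent to $A_t$, which has no eigenvalue for $t<T$. So $u^*\ne0$. By Lemma \ref{rigid}, $W$ is then independent of the sequence $t_n$. Finally, $u^*\in H^s$ by Lemma \ref{sob}.
\end{proof}

When $s\ge1$ we use $W$ to identify $L^2$ with $\bH$, $\phi_j$ with $\be_j$, and $A_t$ with $X_\tau$.

\section{Classification of blow-up}\label{s5}

\subsection{Approximate eigenvectors determine the scale}
Define
\[
\|f\|_\cB=\sum_{m\ge0}2^{m/2}\|\mathbf 1_{[2^m,2^{m+1})}(1+|L|)f\| .
\]
Then $\|f\|_\cB\lesssim\|f\|^{1/2}\|f\|_{\cH^1}^{1/2}$, and $\|f\|_\cB\lesssim\|f\|_{\cH^\sigma}$ for $\sigma>\frac12$.

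\begin{prop}\label{read}
Let $\Phi\in\Sigma$ and $z\in\C$ depend on $t$, with $\Phi\to\phi_j$ in $L^2$ as $t\to T$. Put $r=(A_t-z)\Phi$. For $t$ close to $T$ the following hold.

(a) $\lambda_j+|x_j-z|\lesssim\|r^t\|_{L^2(|x-x_j|\le\lambda_j)}$.

(b) $|Z_j|\lesssim\|r\|_\cB+\|L\Phi\|^{1/2}\|r\|$.

(c) Let $s\ge1$ and $\frac12<\sigma\le1$. If $L\Phi$ is bounded and $\tau^{-k}r\to f$ in $\bH^\sigma$, then $\tau^{-k}Z_j\to\sqrt\pi\,f(y_j)$.
\end{prop}
\begin{proof}
We have $r^t=(x-z)\Phi^t$, and by Proposition \ref{bubbles}(b),
\begin{equation}\label{prof}
\Phi^t(x_j+\lambda_jY)=\frac{e^{i\gamma_j}}{\sqrt{2\pi\lambda_j}}\big(\cR(Y)+o_{L^2}(1)\big).
\end{equation}
Since $\cR$ and $Y\cR$ are linearly independent in $L^2(-1,1)$, (a) follows.

Define the linear functional $\beta_t(f)=P_1(f-\alpha\Phi)$, where $\alpha=P_2(f)/P_2(\Phi)$. It annihilates $\Phi$. By \eqref{Pphi}, $\beta_t=P_1+o(1)P_2$ and $|\alpha|\lesssim\|f\|$. Using \eqref{prof} and $Y\cR=\sqrt2-i\cR$, we get
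\begin{equation}\label{betaZ}
\beta_t(r)=\beta_t((A_t-x_j)\Phi)=(\pi^{-1/2}+o(1))Z_j .
\end{equation}
On the other hand, for $0<\ell\le1$,
\[
|\beta_t(f)|\lesssim\ell^{-1/2}\|f\|+\ell^{1/2}\big(\|Lf\|+\|L\Phi\|\,\|f\|\big).
\]
This is trivial for $\ell\le\lambda_j$. Otherwise it follows from Lemma \ref{local}(a) applied to $f-\alpha\Phi$. Use it with $\ell^{-1}=1+\|L\Phi\|$ on the part of $f$ where $|L|\le\|L\Phi\|$, and with $\ell=2^{-m}$ on the remaining dyadic pieces. The result is
\begin{equation}\label{betaB}
|\beta_t(f)|\lesssim\|f\|_\cB+\|L\Phi\|^{1/2}\|f\| ,
\end{equation}
which proves (b).

In the setting of (c), first take $f\in\bH^1$. Then $f-\alpha\Phi$ is bounded in $\cH^1$, and $(f-\alpha\Phi)^t$ converges weakly to the field component of $f$. Lemma \ref{local}(b) gives $\beta_t(f)\to f(y_j)$. By \eqref{betaB} and density, this holds for all $f\in\bH^\sigma$. Now use \eqref{betaZ}.
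\end{proof}

Throughout the rest of this section, $\Lambda=|\tau|^{-1/2}$.

\subsection{The range $0\le s\le\frac32$}
There is no quantized regime in this range, so we must prove the exotic bound. Fix $m_1\in C_c^\infty(-2,2)$ equal to $1$ on $[-1,1]$, and let $m=m_1(\cdot/\Lambda)$. Take $\Phi=m(L)\phi_j$ and $z=y_j$. Then
\[
r=r'+2\tau L\Phi,\qquad r'=-[m(L),A_T]\phi_j .
\]
The function $m^{[1]}(\xi,\eta)$ vanishes when $|\xi|,|\eta|\le\Lambda$, and is otherwise $O(1/\max(|\xi|,|\eta|))$. By \eqref{mcomm},
\[
r'=im'(L)\phi_j+b(L)u_0,\qquad |b(\xi)|\lesssim\frac{\mathbf 1_{|\xi|\ge\Lambda}}{|\xi|}+\frac{\mathbf 1_{|\xi|<\Lambda}}\Lambda\,|\mu_{\phi_j}|(\{|\eta|\ge\Lambda\}).
\]
As $u_0,\phi_j\in\cH^s$, we have $|\mu_{\phi_j}|(\{|\eta|\ge\Lambda\})=o(\Lambda^{-2s})$. Hence
\[
\|r'\|=o(\Lambda^{-1-s}),\qquad\|r'\|_\cB=o(\Lambda^{-\frac12-s}).
\]
Also, for some sequence $(c_n)\in\ell^2$,
\[
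\|\tau L\Phi\|_\cB\lesssim\Lambda^{-2}\sum_{2^n\le4\Lambda}2^{n(\frac32-s)}c_n .
\]
This is $o(\Lambda^{-\frac12-s})$ for $s<\frac32$, and $o(\Lambda^{-2}(\log\Lambda)^{1/2})$ for $s=\frac32$.

If $s\ge1$, then $L\Phi$ is bounded. If $s<1$, then $\|L\Phi\|=o(\Lambda^{1-s})$, so $\|L\Phi\|^{1/2}\|r\|=o(\Lambda^{-\frac12-s})$. In both cases Proposition \ref{read}(b) gives the exotic bound for $\lambda_j=|Z_j|^2$.

\subsection{Expansion of the eigenvector}\label{expand}
This subsection applies to any configuration with $w\in H^s$ and $s>\frac32$. Fix $j$, and put $\sigma_n=s+1-2n$ and $\varphi_0=\be_j$.

Let $n\ge1$ with $\sigma_n>\frac12$. Suppose that $\varphi_l\in\Sigma\cap\bH^{s-2l}$ has been constructed for $l<n$, with $\varphi_l\perp\be_j$ for $l\ge1$. Define
\[
a_n=2\langle L\varphi_{n-1},\be_j\rangle,\qquad r_n=2L\varphi_{n-1}-\sum_{l=1}^na_l\varphi_{n-l},\qquad\omega_n=r_n(y_j).
\]
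Then $r_n\in\bH^{\sigma_n}$ and $r_n\perp\be_j$. If $\omega_n\ne0$ or $\sigma_n\le\frac52$, we stop. Otherwise \eqref{div} provides $\varphi_n\in\Sigma\cap\bH^{s-2n}$ with $\varphi_n\perp\be_j$ and $(X-y_j)\varphi_n=-r_n$, and we continue.

Let $n$ be the stopping index, and set
\[
\Phi=\sum_{l<n}\tau^l\varphi_l,\qquad z=y_j+\sum_{l=1}^n\tau^la_l .
\]
Then $\Phi\to\be_j$ in $\bH^1$, and comparing powers of $\tau$ gives
\begin{equation}\label{quasi}
(X_\tau-z)\Phi=\tau^nr_n+O_{\bH^1}(|\tau|^{n+1}).
\end{equation}

\subsection{The range $s>\frac32$}
Apply Section \ref{expand} to the configuration of Proposition \ref{model}. If $\omega_n\ne0$, then Proposition \ref{read}(c) gives
\begin{equation}\label{quant}
Z_j=(\sqrt\pi\,\omega_n+o(1))\tau^n .
\end{equation}
The condition $\sigma_n>\frac12$ means $n<\frac s2+\frac14$, so this is the quantized regime.

Now suppose $\omega_n=0$, so that $\sigma=\sigma_n\in(\frac12,\frac52]$. Let $f_m$, $m\ge0$, be the Littlewood--Paley pieces of the field component of $r_n$. Then $\|f_m\|=2^{-m\sigma}c_m$ with $(c_m)\in\ell^2$. Fix $e\in C_c^\infty$ with $e(y_j)=1$, and put
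\[
\tilde f_m=f_m-f_m(y_j)e,\qquad g_m=\frac{\tilde f_m}{x-y_j}.
\]
Since $\omega_n=0$, we have $\sum_m\tilde f_m=\sum_mf_m$. Bernstein's inequality and \eqref{div} give
\[
\|\tilde f_m\|_\cB\lesssim2^{m/2}\|f_m\|,\qquad\|g_m\|_{H^k}\lesssim2^{m(k+1)}\|f_m\|\quad(k=1,2).
\]
By \eqref{Bbd} and $s-1>\frac12$, it follows that $\|g_m\|_\cB+\|Lg_m\|_\cB\lesssim2^{5m/2}\|f_m\|$. Set
\[
\tilde\Phi=\Phi-\tau^ng,\qquad g=\sum_{2^m\le\Lambda}g_m+\sum_{l\ne j}\frac{\langle r_n,\be_l\rangle}{y_l-y_j}\be_l .
\]
As $\|g\|_{\bH^1}\lesssim\Lambda^{3/2}$, we still have $\tilde\Phi\to\be_j$ in $\bH^1$. By \eqref{quasi},
\[
(X_\tau-z)\tilde\Phi=\tau^n\sum_{2^m>\Lambda}\tilde f_m-\tau^n(2\tau L+y_j-z)g+O_{\bH^1}(|\tau|^{n+1}).
\]
Proposition \ref{read}(b) therefore yields
\[
|Z_j|\lesssim|\tau|^n\Big(\sum_{2^m>\Lambda}2^{m(\frac12-\sigma)}c_m+\Lambda^{-2}\sum_{2^m\le\Lambda}2^{m(\frac52-\sigma)}c_m+\Lambda^{-2}\Big).
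\]
For $\sigma<\frac52$ this is $o(|\tau|^n\Lambda^{\frac12-\sigma})=o(|\tau|^{\frac s2+\frac14})$. The case $\sigma=\frac52$ occurs only when $s+\frac12\in2\N$, and there the Cauchy--Schwarz inequality costs a factor $(\log\Lambda)^{1/2}$. This is the exotic regime. The two regimes exclude each other because $2k<s+\frac12$.

\subsection{Translation parameters and uniqueness}
Let $s\ge1$. Take $\Phi=\phi_j$ and $z=y_j+2\nu_j\tau$, so that $r=2\tau(L-\nu_j)\phi_j$. The vector $(L-\nu_j)\phi_j$ is orthogonal to $\phi_j$. By Proposition \ref{bubbles}, its image under $U(t)$ has vanishing mass on $|x-x_j|\le\lambda_j$. Proposition \ref{read}(a) gives
\begin{equation}\label{otau}
\lambda_j+|x_j-z|=o(|\tau|),
\end{equation}
which proves \eqref{transl}.

Let $s\ge2$. By the dichotomy, $\lambda_j\lesssim\tau^2$. The vector $f=(A_t-x_j)\phi_j=r+(z-x_j)\phi_j$ satisfies $\|f\|_{\cH^1}\lesssim|\tau|$, and $|P_2(f)|\lesssim|Z_j|\lesssim|\tau|$ by \eqref{prof}. Let $g=\chi f^t$, with $\chi$ as in the proof of Lemma \ref{local}(b). By that lemma, $\|g\|_{L^\infty}+\|L_{u(t)}g\|\lesssim|\tau|$. Put $h=\frac12\log((x-x_j)^2+\lambda_j^2)$. Since $z=\langle A_t\phi_j,\phi_j\rangle$,
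\[
z-x_j=\int(x-x_j)|\phi_j^t|^2=\int h'|g|^2+O(\lambda_j+\|f\|^2).
\]
With $F=\overline{u(t)}g$, integration by parts gives
\[
\int h'|g|^2=2\Im\langle L_{u(t)}g,hg\rangle+2\Im\langle\Pi_+F,hF\rangle .
\]
The first term is $O(\tau^2)$, as $h$ is bounded in $L^2_\loc$. The second has modulus $|\langle[h,\Pi_+]F,F\rangle|$. By the commutator theorem of \cite{CRW}, this is $\lesssim\|h\|_{\mathrm{BMO}}\|F\|^2\lesssim\tau^2$. Hence $x_j-z=O(\tau^2)$.

Finally, suppose two $H^1$-solutions have the same $T,u^*,y_j,\nu_j$. By Proposition \ref{model}, and since $x=A_T-2TL$, the triples of their initial data are unitarily equivalent. By Lemma \ref{rigid}, the data, and hence the solutions, differ by a constant phase. That phase is $1$ because $u^*\ne0$. This completes the proof of Theorem \ref{main}. \qed

\section{Construction of blow-up solutions}\label{s6}

Throughout this section we fix a configuration with $N\ge1$ and $w\in H^s$, $s\ge1$.

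\subsection{From configurations to solutions}
\begin{prop}\label{rep}
If $X_\tau$ has no eigenvalue, then $(X_\tau,L,\bu)$ is unitarily equivalent to $(x,L_v,v)$ for some $v\in H^s$. If $w\in L^2_+$, then $v\in L^2_+$.
\end{prop}
\begin{proof}
\underline{\textbf{Step 1.}} We show that the spectral measure of $\bu$ for $X_\tau$ has a bounded density. Let $z=y+i\eta$ with $\eta>0$, and put $\psi_z=(X_\tau-z)^{-1}\bu$ and $G(z)=\langle\psi_z,\bu\rangle$. By Lemma \ref{weyl}, $\psi_z,\psi_{\bar z}\in\Sigma$. Applying \eqref{form} to this pair gives
\[
i\Big(G'-\frac{G^2}{2\pi}\Big)=\langle\psi_z,L\bu\rangle-\langle L\bu,\psi_{\bar z}\rangle .
\]
Since $\|\psi_z\|^2=\|\psi_{\bar z}\|^2=\Im G/\eta$, we obtain
\begin{equation}\label{ric}
|\partial_\eta G|\le\frac{|G|^2}{2\pi}+2\|L\bu\|\Big(\frac{|G|}\eta\Big)^{1/2}.
\end{equation}
The measure is finite and has no atoms, so $\eta|G|\to0$ uniformly in $y$ as $\eta\to0$. For small $\eta$, the first term on the right of \eqref{ric} is thus at most $|G|/4\eta$. Gronwall's inequality for $|G|^{1/2}$ gives $|G|\lesssim\eta^{-1/4}$. Inserting this in \eqref{ric} gives $|\partial_\eta G|\lesssim\eta^{-5/8}$. So $G$ is bounded, and so is the density.

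\underline{\textbf{Step 2.}} By Step 1 and Plancherel's theorem, the operator
\[
K=\frac1{2\pi}\int_0^\infty\langle\cdot,e^{i\beta X_\tau}\bu\rangle\,e^{i\beta X_\tau}\bu\,d\beta
\]
is bounded. By \eqref{weyl2}, $e^{-i\alpha X_\tau}(L+K)e^{i\alpha X_\tau}=L+K+\alpha$. The Stone--von Neumann theorem \cite[Theorem VIII.14]{RS} identifies $(X_\tau,L+K)$ with $(x,D)$ on $L^2(\R;\mathcal K)$, for some Hilbert space $\mathcal K$. In this representation $\bu$ is a bounded function $v\in L^2(\R;\mathcal K)$, and $K=SS^*$ with $S=v\Pi_+$.

The operator $(D+i)^{-1}S$ is Hilbert--Schmidt. Hence $(L+i)^{-1}-(D+i)^{-1}$ is trace class. By the Kuroda--Birman theorem \cite[Theorem XI.9]{RS}, two self-adjoint operators with trace-class resolvent difference have unitarily equivalent absolutely continuous parts. So the absolutely continuous spectrum of $L$ has multiplicity $\dim\mathcal K$. The same argument applied to \eqref{Ldef} compares $L$ with $D\oplus0$ and gives multiplicity one. Thus $\mathcal K=\C$ and $L=L_v$. By Lemma \ref{sob}, $v\in H^s$.

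\underline{\textbf{Step 3.}} Let $w\in L^2_+$. Then $w_j\in L^2_+$, by the integral formula for $w^{[1]}$. If $\hat f\in C_c^\infty(-\infty,0)$, then \eqref{Ldef} gives $Lf=Df$. For $\beta\ge0$ the group $e^{-i\beta(x+2\tau D)}$ preserves this class of functions, so it agrees with $e^{-i\beta X_\tau}$ on it. Therefore $\langle f,e^{i\beta X_\tau}\bu\rangle=0$ for $\beta\ge0$, and $(L+K)f=Df$.

It follows that $M=(L^2_+)^\perp\oplus0$ reduces $L+K$, and that the restriction is equivalent to multiplication by $\xi$ on $L^2(-\infty,0)$. Since $L+K$ has simple spectrum, $M$ is its negative spectral subspace. As $\bu\perp M$, we conclude that $v\in L^2_+$.
\end{proof}

\begin{prop}\label{realize}
Suppose $X_\tau$ has no eigenvalue for $-T\le\tau<0$. Then there is an $H^s$-solution that blows up at $T$ and whose limiting configuration is the given one. It is chiral if $w\in L^2_+$.
\end{prop}
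\begin{proof}
Apply Proposition \ref{rep} at $\tau=-T$, and let $u$ be the maximal $H^s$-solution with $u(0)=v$. Its operator $A_t$ is equivalent to $X_{t-T}$. By Propositions \ref{conj} and \ref{bubbles}(c), the maximal time is the first $t$ at which $A_t$ has an eigenvalue, namely $T$. By Proposition \ref{model} and Lemma \ref{rigid}, the limiting configuration is the given one, after $u$ is multiplied by a constant phase. For chirality, apply Proposition \ref{rep} at each time and use Lemma \ref{rigid}.
\end{proof}

To verify the hypothesis of Proposition \ref{realize} we use the following fact.

\begin{lem}\label{near}
Let $\tau_n\to0$ and $X_{\tau_n}\psi_n=\eta_n\psi_n$, with $\|\psi_n\|=1$ and $\langle\bu,\psi_n\rangle=\sqrt{2\pi}$. Along a subsequence, $\eta_n\to y_j$ and $\psi_n\to\be_j$ for some $j$.
\end{lem}
\begin{proof}
The spectral measure of $\bu$ for $X_{\tau_n}$ has an atom of mass $2\pi$ at $\eta_n$, and it converges to the one for $X$. So a subsequence of $\eta_n$ tends to some $y_j$. Testing against $\Sigma$, we see that any weak limit $\psi$ of $\psi_n$ satisfies $X\psi=y_j\psi$. Since $\langle\bu,\psi\rangle=\sqrt{2\pi}$, we get $\psi=\be_j$. The norms converge, so the convergence is strong.
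\end{proof}

\subsection{Quantized rates}
\begin{proof}[Proof of Theorem \ref{exist}(1)]
Fix $j$ and write $k=k_j$, $\xi=x-y_j$. Run the expansion of Section \ref{expand} with $s$ large. We claim that, for $1\le n\le k$, the field component of $r_n$ is a smooth function of the form $b_n\xi^{2(k-n)}+O(|\xi|^{2(k-n)+1})$.

For $n=1$ this component is $2w_j$, so $b_1=-2iq_j/\sqrt{2\pi}$. Let $1\le n<k$. Since $\varphi_n\perp\be_j$, the field components of $L\varphi_n$ and $D\varphi_n$ differ near $y_j$ by a smooth multiple of $w$. The field components of $\varphi_0,\dots,\varphi_n$ are $O(|\xi|^{2(k-n)-1})$. So the leading term of $r_{n+1}$ comes from $-2D(r_n/\xi)$, and $b_{n+1}=2i(2(k-n)-1)b_n$. This proves the claim. The expansion therefore stops at $n=k$, with
\[
\omega_k=b_k=-\frac{(2i)^k(2k-3)!!}{\sqrt{2\pi}}\,q_j\ne0 .
\]
By Proposition \ref{realize} and \eqref{quant}, it remains to show that $X_\tau$ has no eigenvalue for small $\tau<0$.

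Suppose otherwise. Take $\tau_n,\eta_n,\psi_n$ and $j$ as in Lemma \ref{near}, and let $\Phi,z$ be as in \eqref{quasi} at $\tau=\tau_n$. Pairing \eqref{quasi} with $\psi_n$ and using $r_k\perp\be_j$ gives $\eta_n-z=o(|\tau_n|^k)$. Put
\[
g_n=\tau_n^{-k}\big(\Phi-\langle\Phi,\psi_n\rangle\psi_n\big),\qquad f_n=(X_{\tau_n}-\eta_n)g_n .
\]
Then $g_n\in\Sigma$ by Lemma \ref{eig}, and $f_n\to r_k$ in $\bH^1$. By \eqref{form},
\[
\|g_n\|^2\le\tfrac1{2\pi}|\langle g_n,\bu\rangle|^2+2\|g_n\|\,\|Lf_n\| .
\]
Suppose $\|g_n\|\to\infty$ along a subsequence. Every weak limit of $g_n/\|g_n\|$ lies in $\ker(X-y_j)=\C\be_j$. It is also orthogonal to $\be_j=\lim\psi_n$, so it vanishes. Dividing the last inequality by $\|g_n\|^2$ then gives $1\le0$. Hence $g_n$ is bounded, and a weak limit $g$ satisfies $(X-y_j)g=r_k$. This forces $\omega_k=r_k(y_j)=0$, a contradiction.
\end{proof}

\subsection{Exotic rates}
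\begin{proof}[Proof of Theorem \ref{exist}(2) and (3)]
Let $F(\rho)=\rho^{p-1}e^{-\rho}$ with $p>\frac32$, or $F(\rho)=\exp(-\rho^{-\kappa}-\rho)$ with $0<\kappa<2$. Take $N=1$, $y_1=\nu_1=0$, and
\[
w(x)=F(e^{i\pi/4}|x|)\,\mathbf 1_{x<0}.
\]
In the first case $w\in H^s$ for all $s<p-\frac12$. In the second, $w\in H^\infty$. Put
\[
J(\tau)=\int_0^\infty e^{-\rho^2/4|\tau|}F(\rho)\,\frac{d\rho}\rho>0 .
\]

For $\Psi=g+a\be_1\in\Sigma$, define
\[
h=\Pi_+(\bar wg)+\frac{ia}{\sqrt{2\pi}\,x},\qquad I_\Psi(y)=2\tau\,\big(e^{i\tau\partial_{xx}}(wh)\big)(y).
\]
The function $I_\Psi$ is continuous, because $wh\in L^1$. The field component of $(X_\tau-z)\Psi$ is $(x+2\tau D-z)g-2\tau wh$. Applying $e^{i\tau\partial_{xx}}$ turns it into
\begin{equation}\label{free}
(x-z)\,e^{i\tau\partial_{xx}}g-I_\Psi .
\end{equation}

\underline{\textbf{Step 1.}} We claim that if $\tau\to0^-$, $\Psi\to\be_1$ in $\bH$, and $y=o(|\tau|)$ is real, then
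\begin{equation}\label{osc}
|I_\Psi(y)|=(1+o(1))\frac{|\tau|^{1/2}}{\sqrt2\,\pi}J(\tau).
\end{equation}
Indeed,
\[
|I_\Psi(y)|=\frac{|\tau|^{1/2}}{\sqrt\pi}\Big|\int_{-\infty}^0e^{ix^2/4\tau}e^{-ixy/2\tau}F(-e^{i\pi/4}x)h(x)\,dx\Big| .
\]
Since $\bar wg\in H^1$, the function $\Pi_+(\bar wg)$ is holomorphic in the upper half-plane, and bounded and continuous up to the boundary. In the sector $\frac{3\pi}4\le\arg x\le\pi$ we have $|e^{ix^2/4\tau}|\le1$ and $|F(-e^{i\pi/4}x)|\lesssim|x|^{1/2}e^{-|x|/2}$. So we may rotate the contour to the ray $x=e^{3\pi i/4}\rho$, $\rho>0$.

On this ray the Gaussian and $F$ give the positive factor $e^{-\rho^2/4|\tau|}F(\rho)$. Moreover $|\Pi_+(\bar wg)(x)|\lesssim\|w\|\|g\|/\rho$. Hence, uniformly in $\rho$,
\[
h(x)=\frac{i+o(1)}{\sqrt{2\pi}\,x},\qquad e^{-ixy/2\tau}=1+o(1)\rho e^\rho .
\]
The errors contribute $o(J)$ from $\rho\le1$. From $\rho>1$ they contribute $O(e^{-1/4|\tau|})$, which is also $o(J)$ because $J\gtrsim e^{-1/16|\tau|}$. This proves \eqref{osc}.

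\underline{\textbf{Step 2.}} We show that $X_\tau$ has no eigenvalue for small $\tau<0$. Otherwise take $\tau_n,\eta_n,\psi_n\to\be_1$ as in Lemma \ref{near}. Pairing the eigenvalue equation with $\be_1$ gives
\[
\eta_n\langle\psi_n,\be_1\rangle=2\tau_n\langle\psi_n,L\be_1\rangle=o(|\tau_n|),
\]
since $\nu_1=0$. By \eqref{free}, $I_{\psi_n}/(x-\eta_n)\in L^2$. So $I_{\psi_n}(\eta_n)=0$, which contradicts \eqref{osc}. Proposition \ref{realize} now provides a blow-up solution.

\underline{\textbf{Step 3.}} We compute its rate. Fix $e\in C_c^\infty$ with $e(0)=1$, and let $f=e-\alpha\be_1$ with $\alpha=P_2(e)/P_2(\be_1)=O(1)$. Set
\[
z=x_1-i\lambda_1,\qquad\Psi=\pi^{-1/2}Z_1(X_\tau-z)^{-1}f=g+a\be_1 .
\]
Then $\Psi^t=(2\pi)^{-1/2}[\cR]_{\lambda_1,\gamma_1,x_1}f^t$. The functions $f^t$ are bounded in $L^2$ and converge weakly to $e$. By Lemma \ref{local}(b), they are uniformly close to $e(0)=1$ near $0$. Hence $\Psi\to\be_1$, and in particular $\|g\|\to0$. By \eqref{free},
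\[
(x-z)\,e^{i\tau\partial_{xx}}g=\pi^{-1/2}Z_1\,e^{i\tau\partial_{xx}}e+I_\Psi .
\]
At some point $y\in[x_1,x_1+\lambda_1]$, the left side has modulus at most $\sqrt2\,\lambda_1^{1/2}\|g\|=o(|Z_1|)$. By \eqref{otau}, $y=o(|\tau|)$, and so $(e^{i\tau\partial_{xx}}e)(y)\to1$. Now \eqref{osc} gives
\[
\lambda_1(t)=(1+o(1))\frac{|\tau|}{2\pi}J(\tau)^2 .
\]

For the first choice of $F$, scaling gives $J=(c+o(1))|\tau|^{(p-1)/2}$ with $c>0$. This proves (2). For the second, Laplace's method gives
\[
\log J=-(1+o(1))\min_{\rho>0}\Big(\frac{\rho^2}{4|\tau|}+\rho^{-\kappa}\Big)=-(c+o(1))|\tau|^{-\frac\kappa{\kappa+2}} .
\]
As $\frac\kappa{\kappa+2}$ ranges over $(0,\frac12)$, this proves (3).
\end{proof}

\section{Compactly supported data}\label{s7}

\begin{proof}[Proof of Theorem \ref{compact}]
Theorem \ref{main} applies for every $s$. So it suffices to show that $\lambda_j(t)\gtrsim(T-t)^M$ for some $M$.

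For $\Im z>0$ and $0<t\le T$, let $G(t,z)=\langle(A_t-z)^{-1}u_0,u_0\rangle$. The operator $B(t,z)=\bar u_0(x+2tD-z)^{-1}u_0$ has kernel
\[
\frac i{2t}\,\overline{u_0(x)}\,e^{-i[(x-z)^2-(x'-z)^2]/4t}\,u_0(x')\,\mathbf 1_{x>x'} .
\]
Since $u_0$ has compact support, $B$ extends to a holomorphic family of Hilbert--Schmidt operators on $(\C\setminus\{0\})\times\C$. Let $\chi\in C_c^\infty$ equal $1$ on the support of $u_0$. For real $t$ and $\Im z>0$, the resolvent identity shows that $1-2tB\Pi_+$ is invertible and that
\[
G=\langle(1-2tB\Pi_+)^{-1}B\chi,\chi\rangle .
\]
By the theory of regularized determinants \cite[Chapter 9]{Si}, $G=a/d$, where $a$ and $d=\det_2(1-2tB\Pi_+)$ are holomorphic on $(\C\setminus\{0\})\times\C$. Moreover $d(T,\cdot)\not\equiv0$.

By the Weierstrass preparation theorem and Puiseux's theorem, near $(T,y_j)$ the function $d$ is a nonvanishing factor times a finite product $\prod_l(z-z_l(t))$. Here each $z_l$ is a convergent power series in a fractional power of $T-t$, and $z_l(T)=y_j$. For $t<T$ close to $T$, each $z_l(t)$ is either identically real, or satisfies $|\Im z_l(t)|\gtrsim(T-t)^{M_l}$ for some $M_l$.

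For $t<T$, the function $G(t,\cdot)=2\pi i\,\Pi_+|u(t)|^2$ is bounded on the upper half-plane, so it has no real pole. Hence $a$, divided by the product of the real factors, is holomorphic in $z$ on a fixed disc around $y_j$. By the maximum principle, this quotient is bounded uniformly in $t$. For real $y$ near $y_j$ we conclude that
\[
\pi|u(t,y)|^2=\Im G(t,y)\lesssim(T-t)^{-M},\qquad M=\sum_lM_l .
\]
On the other hand, $u(t)$ has mass $\gtrsim1$ on $|x-x_j|\le\lambda_j$. Therefore $\lambda_j\gtrsim(T-t)^M$.
\end{proof}

\end{document}
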